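\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\title[Aspherical irregular surfaces]
{On the inequality $K^2\geq 8\chi$ for aspherical irregular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{prob}{Main Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\one}{\mathbf{1}}
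\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\subjclass{14J29 (primary), 32Q55, 58J22}
\keywords{Irregular surfaces, aspherical manifolds, signature, $L^2$-index}

\begin{abstract}
Surfaces isogenous to a product are aspherical and satisfy $K^2=8\chi$. We
prove that no aspherical irregular K\"ahler surface lies below this line: its
signature is non-negative. Nothing is assumed about curvature, and nothing
about the fundamental group except that a subgroup of finite index has infinite
abelianization. In particular, an aspherical surface of general type with
$p_g=q=1$ has $K^2=8$ or $K^2=9$, and both cases occur. The proof compares the
$L^2$-index of a square root of the canonical bundle with a generic vanishing
theorem on the level curves of an Albanese integral.
\end{abstract}
\maketitle

\section{Introduction}
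Minimal surfaces of general type with $p_g=q=1$ satisfy $2\le K^2\le 9$, and
they are far from being classified. The best understood examples with $K^2=8$
are the surfaces \emph{isogenous to a product}, that is the free quotients
$(C\times F)/G$ of a product of curves (\cite{Ca00}). They were classified by
Polizzi in the unmixed case with $G$ abelian (\cite{Pol08}) and by Carnovale
and Polizzi in general (\cite{CP09}). For $K^2=9$ there is the ball quotient of
Cartwright and Steger (\cite{CS10}, \cite{CKY17}). All these surfaces are
\emph{aspherical}, i.e.\ their universal cover is contractible. One may ask
whether the same can happen for a smaller value of $K^2$. Since
$K_S^2-8\chi(\mO_S)$ is the signature $\sigma(S)$, this is a special case of
the following question, raised by Albanese, Di Cerbo and Lombardi in
\cite{ADL25}.

\begin{prob}
Decide whether every aspherical surface of general type satisfies
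$K_S^2\ge 8\chi(\mO_S)$.
\end{prob}

The inequality holds for ball quotients, for Kodaira fibrations and for
K\"ahler surfaces of non-positive sectional curvature (see \cite{Zh95}). For
arbitrary aspherical surfaces of general type, the results of Johnson and
Kotschick (\cite{JK93}) give $c_2\ge|\sigma|$. This was improved in
\cite{ADL25} to $c_2\ge\frac95|\sigma|$, which amounts to $K^2\ge3\chi$. Di
Cerbo and Pardini (\cite{DP23}) observed that $K^2\geq 6\chi$ would follow from
a conjecture of Liu, Maxim and Wang. In this paper we obtain the optimal bound
for all irregular surfaces.

\begin{teoA}[see Theorem \ref{aspherical}]
Let $S$ be a compact K\"ahler surface with $\pi_2(S)=0$, for instance an
aspherical one. If $S$, or some finite \'etale cover of $S$, is irregular, then
\[
K_S^2\ge 8\chi(\mO_S).
\]
\end{teoA}

This is deduced from a statement which says what kind of sphere a negative
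signature produces.

\begin{teoB}[see Theorem \ref{main}]
Let $S$ be an irregular compact K\"ahler surface with $K_S^2<8\chi(\mO_S)$, and
let $X$ be its universal cover. Then there is a map $S^2\to X$ on which either
$K_X$ has odd degree, or some square integrable holomorphic $2$-form has a
non-zero period.
\end{teoB}

\begin{corC}[see Corollary \ref{geography}]
An aspherical irregular surface of general type satisfies
$8\chi\le K^2\le9\chi$, and both bounds are attained for every $\chi\ge1$. In
particular the values of $K^2$ for aspherical surfaces of general type with
$p_g=q=1$ are exactly $8$ and $9$.
\end{corC}

We do not solve the Main Problem for surfaces all of whose finite \'etale
covers are regular, and we do not characterize the case of equality; see Remark
\ref{open}.

Let us describe the idea of the proof. Suppose first that $S$ is a spin surface
fibred over an elliptic curve, and that $L$ is a square root of $K_S$. If $L$
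has no cohomology on the general fibre, then $\sigma/8=-\chi(L)$ counts the
fibres on which $L$ meets the theta divisor, so it is non-negative. This is a
familiar source of inequalities for fibred surfaces (compare \cite{Mo98}). In
general $L$ does have cohomology on the fibres, and we would like to move it
off the theta divisor by a section of the relative Picard variety. We take a
local section with a simple pole and a very small residue. The obstruction to
extending it is a holomorphic $2$-form. On a contractible universal cover the
real part of this form is the curvature of a line bundle, so the obstruction
can be cancelled. What remains is a failure of holomorphicity near the pole.
Its cost is finite, and it becomes negligible when the poles are spread thinly
over the universal cover of the base.

Section \ref{background} recalls the $L^2$-index theory of Atiyah
(\cite{At76}). Twisting by a line bundle that exists only on the universal
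cover is an idea of Gromov (\cite{Gr91}). Our twists are random and invariant
only in law, as in Connes' theory of random operators (\cite{Co79}); this also
allows us to replace the fibration by any holomorphic $1$-form.
In Section \ref{leaves} we prove the vanishing theorem on the fibres
(Proposition \ref{vanishing}), by a first order argument in the spirit of Green
and Lazarsfeld (\cite{GL87}).
Section \ref{twist} constructs the twist. Spreading out the poles plays the
role of the \'etale covers in Pardini's proof of the Severi inequality
(\cite{Pa05}).
Section \ref{estimate} contains the proof of Theorem B. There we count small
eigenvalues as in Demailly's Morse inequalities (\cite{De85}), starting from
the identity used by Witten for the monopole equations on K\"ahler surfaces
(\cite{Wi94}).
Theorem A and Corollary C are proved in Section \ref{applications}.

\medskip
\noindent\textbf{Notations and conventions.}
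Throughout, $S$ is a compact K\"ahler surface with metric $g$ and K\"ahler form
$\omega$, and $\Lambda$ is the contraction with $\omega$. We denote by $X$ the
universal cover, by $\Gamma$ the deck group and by $\mF\subset X$ a relatively
compact Borel fundamental domain. The \emph{curvature} of a unitary connection
$\nabla$ on a line bundle is the real form $i\nabla^2$. \emph{Bounded geometry}
means a lower bound on the injectivity radius and bounds on all derivatives of
the curvature. We write $\E$ for expectation and $\one_Z$ for the
characteristic function of $Z$. The positive constants $c,C$ depend only on the
data fixed in Section \ref{setup} and on cut-off functions chosen once and for
all. The constants $C'$ may depend on every parameter except the integer $N$.

\section{Analytic background}\label{background}

\subsection{Twisted half-canonical bundles}\label{setup}
Until the end of Section \ref{estimate} we assume that $q(S)>0$ and that
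\begin{itemize}
\item[(H1)] $K_X$ has a square root $L$;
\item[(H2)] every square integrable holomorphic $2$-form on $X$ is exact.
\end{itemize}
Integrating a non-zero holomorphic $1$-form of $S$ we get a non-constant
holomorphic function
\[
h\colon X\longrightarrow\C,\qquad h(\gamma x)=h(x)+p(\gamma)\quad(\gamma\in\Gamma).
\]
The function $|dh|^2=\Lambda(i\,dh\wedge d\bar h)$ descends to $S$ and has
positive integral. So, for $c_0>0$ large, by solving a Poisson equation on $S$
we find a Hermitian metric on $K_S$ whose curvature $\kappa$ satisfies
\begin{equation}\label{kappa}
\tfrac12\Lambda\kappa\le c_0|dh|^2-1 .
\end{equation}
We give $L$ the square root of this metric and its Chern connection $\nabla$.

If $\theta=dA$ is an exact real $2$-form on $X$, let $L_\theta$ be the bundle
$L$ with the connection $\nabla-iA$, of curvature $\kappa/2+\theta$. As $X$ is
simply connected, $L_\theta$ does not depend on $A$, up to an isomorphism which
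is unique up to a constant phase. By Michael's selection theorem for
surjections of Fr\'echet spaces we may let $A$ depend continuously on $\theta$
in the $C^\infty_{\rm loc}$ topology, with $A=0$ for $\theta=0$. We do not
assume that $\theta$ has type $(1,1)$, so on $L_\theta$ we have
$\db^2=-i\theta^{0,2}$. The Dirac operator of $L_\theta$ is
\[
D_\theta(\alpha,\beta)=\db\alpha+\db^*\beta,\qquad
\alpha\in L^2(X,L_\theta),\quad\beta\in L^2(X,\Lambda^{0,2}\otimes L_\theta).
\]
All the first order differential operators below have bounded symbol and act on
complete manifolds. Hence smooth compactly supported sections are dense in
their maximal domains.

\subsection{Covariant operators}\label{covariant}
Let $\Gamma$ act on a probability space $\Omega$, preserving the measure. A
\emph{random form} is a measurable family $(\theta_\xi)_{\xi\in\Omega}$ of
smooth forms on $X$ with $\theta_{\gamma\xi}=\gamma_*\theta_\xi$. It is
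\emph{tempered} if all its $C^k$-norms on compact sets have finite moments of
all orders.

Let $\theta$ be an exact real random $2$-form. Each $\gamma$ lifts to an
isomorphism $L_{\theta_\xi}\to L_{\theta_{\gamma\xi}}$, unique up to a phase. A
measurable family of operators, or of closed subspaces, of the spaces of
$L^2$-forms with values in $L_{\theta_\xi}$ is \emph{covariant} if it is
compatible with these lifts. The uniformly bounded covariant operators form a
von Neumann algebra with the faithful normal semifinite trace
$\tau(B)=\E\operatorname{tr}(\one_\mF B\one_\mF)$. If $B$ has a kernel, then
\begin{equation}\label{transport}
\|B\|_2^2:=\tau(B^*B)=\E\int_{\mF}\int_X|B(x,y)|^2\,dx\,dy
=\E\int_X\int_{\mF}|B(x,y)|^2\,dx\,dy.
\end{equation}
The last equality holds for any non-negative $\Gamma$-invariant function on
$\Omega\times X\times X$, by cutting $X$ into translates of $\mF$. The
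dimension of a covariant subspace is the trace of its orthogonal projection. We
shall use the following standard facts (see \cite{Br68}, \cite{Co79}).
\begin{itemize}
\item[(F1)] If a bounded covariant operator is injective on $V$, the closure of
the image of $V$ has dimension $\dim V$.
\item[(F2)] If $\|Bw\|\ge\frac12\|w\|$ for all $w\in V$, then
$\dim V\le4\|B\|_2^2$.
\item[(F3)] The index $\dim\ker B-\dim\ker B^*$ is finite and locally constant
on the set of $\tau$-Fredholm operators, i.e.\ of those which are invertible
modulo $\tau$-compact ones.
\end{itemize}

\subsection{Heat kernels and the index}
Let $H=\nabla^*\nabla$ be the Laplacian of a unitary connection on a line
bundle over a $4$-manifold of bounded geometry. The diamagnetic inequality
(\cite{HSU77}) and the Gaussian bound for the scalar heat kernel (\cite{CLY81})
give, for $0<s\le1$,
\begin{equation}\label{gauss}
|e^{-sH}(x,y)|\le Cs^{-2}e^{-c\,d(x,y)^2/s},\qquad
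\int|e^{-sH}(x,y)|^2dx\le Cs^{-2}.
\end{equation}
Here the constants depend only on the bounds for the geometry, and \emph{not on
the connection}. By the spectral theorem we also have
\begin{equation}\label{smoothing}
\|w-e^{-sH}w\|^2\le s\|\nabla w\|^2 .
\end{equation}

\begin{lemma}\label{heat}
On a manifold of bounded geometry, let $D_n$ and $D$ be operators of Dirac type
which differ by smooth terms of order zero, and let $T\ge1$.
\begin{itemize}
\item[$(i)$] The value $e^{-TD^*D}(x,x)$ is bounded by a fixed polynomial in a
$C^k$-norm of the coefficients of $D$, taken in any unitary gauge on a ball of
fixed radius about $x$.
\item[$(ii)$] If $D_n-D\to0$ in $C^\infty_{\rm loc}$, then
$e^{-TD_n^*D_n}(x,x)\to e^{-TD^*D}(x,x)$ for every $x$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\mathcal D=\left(\begin{smallmatrix}0&D^*\\D&0\end{smallmatrix}\right)$.
The operators $\mathcal D^je^{-T\mathcal D^2}$ have norm bounded in terms of
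$j$ only. Interior elliptic estimates, whose constants are polynomial in the
norms of the terms of order zero, then bound the heat kernel and all its
derivatives locally. This gives $(i)$. In $(ii)$, the self-adjoint operators
$\mathcal D_n$ converge to $\mathcal D$ on the common core $C_c^\infty$, so
$e^{-T\mathcal D_n^2}\to e^{-T\mathcal D^2}$ strongly. The kernels are locally
equicontinuous, hence they converge locally uniformly.
\end{proof}

\begin{proposition}\label{index}
If $\theta$ is tempered, then $D_\theta^*D_\theta$ and $D_\theta D_\theta^*$
have $\tau$-compact resolvent. If $\theta_N$ is a sequence of tempered exact
random forms, with moments bounded independently of $N$, which tends to $0$ in
probability in $C^\infty_{\rm loc}$, then
\[
\lim_{N\to\infty}\ind D_{\theta_N}=-\sigma(S)/8 .
\]
\end{proposition}
\begin{proof}
In a radial gauge the coefficients of $D_\theta$ are bounded in terms of
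$\theta$. So the two heat operators have finite trace by Lemma \ref{heat}
$(i)$, and the polar decomposition gives
\[
\ind D_\theta=\tau(e^{-D_\theta^*D_\theta})-\tau(e^{-D_\theta D_\theta^*}).
\]
For $\theta=\theta_N$ the diagonal values of the kernels converge in
probability by Lemma \ref{heat} $(ii)$, and have bounded second moments by
$(i)$. Hence $\ind D_{\theta_N}\to\ind D_0$. By the $L^2$-index theorem for
projective actions (\cite{At76}; \cite{Gr91}, 2.3.B; \cite{MM99}),
\[
\ind D_0=\int_Se^{c_1(K_S)/2}\operatorname{Td}(S)
=\chi(\mO_S)-\tfrac18K_S^2=-\sigma(S)/8.\qedhere
\]
\end{proof}

\section{Generic vanishing on the leaves}\label{leaves}

\subsection{The leaves}
Let $X^\circ=\{dh\ne0\}$. A \emph{leaf} is a connected component $F$ of a fibre
of $h|_{X^\circ}$. We give it the metric $g_F=|dh|^{-2}g|_F$. By the coarea
formula the volume of $X$ disintegrates as $d\!\vol=d\mu\,d^2h$, where $\mu$ is
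a constant multiple of the area of $g_F$. Let $\db_F$ be the Cauchy--Riemann
operator along the leaves. Its norm for $g_F$ is
$|\db_F\alpha|=|d\bar h\wedge\db\alpha|$.

\begin{lemma}\label{geometry}
The following holds, with bounds independent of the leaf.
\begin{itemize}
\item[$(i)$] $(F,g_F)$ is complete, of bounded geometry, and the inclusion
$F\to X$ has bounded derivatives of all orders.
\item[$(ii)$] The form $\db_F\log(|dh|^2+e)$ is bounded with all its
derivatives along $F$, uniformly for $0\le e\le1$.
\item[$(iii)$] The $g$-area of the part of $F$ in a $g$-ball of radius
$r\le1$ is at most $Cr^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Use the lifts of finitely many charts $(z_1,z_2)$ of $S$, and in each of them
the vector field $v=h_{z_2}\partial_{z_1}-h_{z_1}\partial_{z_2}$. Its complex
flow $\nu\mapsto x(\nu)$ is defined on a disc of fixed radius, has bounded
derivatives and preserves the leaves. Along the flow $|dv/d\nu|\le C|v|$. So on
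a smaller fixed disc $|v(x(\nu))-v(x(0))|\le\frac12|v(x(0))|$, and the flow is
injective there if $x(0)\in X^\circ$. In this chart of the leaf
$g_F=|v|^2|dh|^{-2}|d\nu|^2$, and $|v|^2|dh|^{-2}$ is a constant multiple of
the smooth positive function $|dz_1\wedge dz_2|^{-2}$. This proves $(i)$. Every
iterated derivative of $|dh|^2$ along $v$ and $\bar v$ is $O(|dh|^2)$, which
gives $(ii)$. Finally, the functions $\log|h-b|$, with $b$ in a compact set,
are bounded in $L^1_{\rm loc}$. By the Poincar\'e--Lelong formula the fibres
have bounded area in unit balls, and Lelong's monotonicity formula gives
$(iii)$.
\end{proof}

Covariant families of operators acting leaf by leaf on the spaces $L^2(F,\mu)$
form a second von Neumann algebra (\cite{Co79}), with trace
\[
\tau_F(B)=\E\int_\mF B(x,x)\,d\!\vol(x),
\]
where $B(x,y)$ is the kernel with respect to $\mu$. By Lemmas \ref{heat} and
\ref{geometry}, the operator $\db_F$ on $L$ and its adjoint have Laplacians
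with $\tau_F$-compact resolvent. The same is then true after adding a bounded
covariant operator, and by (F3) this does not change the index.

\subsection{The vanishing theorem}
Let $\Sigma=\{\pm1\}^{\mathbb N\times\Gamma}$ be the space of independent fair
signs $\eps=(\eps_{j,\gamma})$, with $\Gamma$ acting by left translation of the
second index. Let
\[
\An=\{t\in\C\;|\;2<|t|<6\},
\]
with the normalized Lebesgue measure and the trivial action of $\Gamma$. Given
a finite sequence $a=(a_1,a_2,\dots)$ of smooth $(0,1)$-forms with compact
support in $X^\circ$, we put
\[
\ba=\sum_{j,\gamma}\eps_{j,\gamma}\,\gamma_*a_j,\qquad
\Delta_a=\db_F-\db_F\log|dh|-it^{-1}\ba .
\]
Thus $\Delta_a$ is a leafwise Cauchy--Riemann operator on $L$, covariant over
$\Sigma\times\An$. Let $d(a)$ be the $\tau_F$-dimension of its kernel.

\begin{proposition}\label{vanishing}
We have $\inf_a d(a)=0$.
\end{proposition}
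\begin{proof}
Complete the space of finite sequences for the norm
$\sum_j\sup_X\sum_\gamma|\gamma_*a_j|$. The operator $\Delta_a$ and the number
$d(a)$ are defined on this Banach space, and
$\|\Delta_a-\Delta_{a'}\|\le C\|a-a'\|$. Let $P_a$ be the projection on
$\ker\Delta_a$. Since $\|\Delta_aP_{a'}\|\le C\|a-a'\|$, for every $\lambda>0$
we have
\begin{equation}\label{usc}
\tau_F\big((1-P_a)P_{a'}\big)\le
\tau_F\big(\one_{(0,\lambda)}(\Delta_a^*\Delta_a)\big)
+C\lambda^{-1}\|a-a'\|^2d(a').
\end{equation}
The first term on the right tends to $0$ with $\lambda$, and the left-hand side
is at least $d(a')-d(a)$. So $d$ is upper semicontinuous. By Baire's theorem it
has a point of continuity $a$, and it suffices to prove that $d(a)=0$ there. By
continuity and \eqref{usc},
\begin{equation}\label{conv}
\tau_F\big((P_{a'}-P_a)^2\big)=d(a)-d(a')+2\tau_F\big((1-P_a)P_{a'}\big)
\longrightarrow0\qquad(a'\to a).
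\end{equation}

Let $\varphi$ be a test $(0,1)$-form on $X^\circ$, and let $a'$ be obtained by
adding $s\varphi$ to the $j$-th term of $a$. Then $\Delta_{a'}=\Delta_a+sB$,
with $B=-it^{-1}\sum_\gamma\eps_{j,\gamma}\gamma_*\varphi$. If $P^*$ is the
projection on $\ker\Delta_a^*$, then
\[
P^*BP_{a'}=-s^{-1}P^*\Delta_aP_{a'}=0.
\]
Letting $s\to0$ and using \eqref{conv} we get $P^*BP_a=0$. We apply this to all
$j$ and to a countable dense set of forms $\varphi$. It follows that, for
almost all $(\eps,t)$ and almost all leaves $F$, any $\alpha\in\ker\Delta_a$
and $\beta\in\ker\Delta_a^*$ on $F$ satisfy
\[
\sum_\gamma\eps_{j,\gamma}\,\langle(\gamma_*\varphi)\alpha,\beta\rangle_{L^2(F)}=0
\qquad\text{for all }j.
\]
The scalar products form an absolutely summable family, independent of $j$.
Almost surely the rows $(\eps_{j,\gamma})_\gamma$ are dense in
$\{\pm1\}^\Gamma$. Therefore every scalar product vanishes, and so
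$|\alpha||\beta|=0$ on $F$. A solution of a Cauchy--Riemann equation with
bounded coefficient is locally a holomorphic function times a nowhere zero
continuous function. As $F$ is connected, $\alpha=0$ or $\beta=0$.

Thus $\ker\Delta_a^*=0$ on the invariant set $\mathcal E$ of those
$(\eps,t,F)$ for which $\ker\Delta_a\neq0$. So $d(a)$ is the index of the
restriction of $\Delta_a$ to $\mathcal E$. Up to a bounded covariant term,
$\Delta_a$ is the operator $\db_F$ of $L$ for the metric induced by $g$. For
this metric, wedging with $dh$ identifies $K_F$ isometrically with $L^2|_F$.
The Hodge star then exchanges $\ker\db_F^*$ and $\ker\db_F$ on each leaf,
preserving pointwise norms. So the index is zero on $\mathcal E$, and
$d(a)=0$.
\end{proof}

\section{The twisting data}\label{twist}

Fix $\delta>0$. By Proposition \ref{vanishing} and dominated convergence we can
choose a finite sequence $a$, and then $T\ge1$, so that
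\begin{equation}\label{choice}
\tau_F\big(e^{-T\Delta_a^*\Delta_a}\big)<\delta .
\end{equation}
We shall realize the leafwise twist $t^{-1}\ba$, approximately, by a line
bundle on $X$. The next lemma is the only place where (H2) is used. The
operator $\Phi$ is a form of the singular integral operator used by Donaldson
and Sullivan in \cite{DS89}.

\begin{lemma}\label{phi}
There is a linear operator $\Phi$, bounded on each Sobolev space $H^k(X)$,
which sends a real form $s$ of type $(2,0)+(0,2)$ to an exact real $2$-form
with
\[
\Phi(s)^{0,2}=s^{0,2},\qquad \Lambda\Phi(s)=0.
\]
\end{lemma}
\begin{proof}
The form $s$ is self-dual. So its $L^2$ Hodge decomposition is $s=s_0+e+*e$,
where $s_0$ is harmonic and $e$ is a limit of exact forms. Put
$\Phi(s)=s_0+2e$. Its self-dual part is $s$, and this is equivalent to the two
equalities. The Laplacian preserves types, so $s_0$ is the real part of a
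square integrable holomorphic form, and it is exact by (H2). The form $e$ is
closed and pairs to zero with all compactly supported closed forms, so it is
exact too. Finally $\Phi$ is bounded on $L^2$ and commutes with the Laplacian.
\end{proof}

Only the restrictions of the $a_j$ to the leaves matter. So we may write each
$a_j$ as a finite sum of forms $\varphi(w,h)\,d\bar w$, where $(w,h)$ is a chart
of $X^\circ$ onto a bidisc and $\varphi$ has compact support. For $b\in\C$ let
$a_j^b$ be the sum of the forms $\varphi(w,b)\,d\bar w$, extended by zero. There
is $r\in(0,1)$ such that $a_j^b$ is smooth and $\db$-closed on $\{|h-b|<2r\}$.
There it is supported in a fixed compact subset of $X$, it depends smoothly on
$b$, and it vanishes for $|b|$ large.

Choose smooth functions $\eta_1,\eta_2\colon\C\to[0,1]$ with
\[
\eta_1=0\ \text{ on }|t|\le\tfrac12,\quad \eta_1=1\ \text{ on }|t|\ge1,\qquad
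\eta_2=1\ \text{ on }|t|\le\tfrac r2,\quad \eta_2=0\ \text{ on }|t|\ge r .
\]
For $0<\rho<r/12$ define
\begin{gather*}
A_{j,b}=2\re\Big(\eta_1\Big(\frac{h-b}\rho\Big)\,\eta_2(h-b)\,
\frac{\rho}{h-b}\,a_j^b\Big),\qquad
s_{j,b}=2\re\Big(\frac{\db\big(\eta_2(h-b)\big)}{h-b}\wedge a_j^b\Big),\\
\theta_{j,b}=dA_{j,b}-\rho\,\Phi(s_{j,b}).
\end{gather*}
The forms $A_{j,b}$ and $s_{j,b}$ are smooth with compact support, and $s_{j,b}$
does not depend on $\rho$. The $(0,2)$-part of $dA_{j,b}$ consists of two
terms, one for each cut-off, and $\rho\,\Phi(s_{j,b})$ cancels the one coming
from $\eta_2$. So $\theta_{j,b}^{0,2}$ has compact support contained in
$\{|h-b|\le\rho\}$.

Let $N$ be a large integer, and let $\Gamma$ act on the torus
$E_N=\C/N\Z[i]$ by the translations $p(\gamma)$. On the probability space
$E_N\times\Sigma\ni(z,\eps)$ we consider
\begin{equation}\label{theta}
\theta=\sum_{j,\gamma}\ \sum_{b\,\equiv\,z-p(\gamma)}
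\eps_{j,\gamma}\,\gamma_*\theta_{j,b}=dA-\rho\,\vartheta .
\end{equation}
Here the congruence is modulo $N\Z[i]$, and $A$, $\vartheta$ are the same sums
formed with $A_{j,b}$ and $\Phi(s_{j,b})$. We take $N\geq N_0(a)$, so that at
most one $b$ contributes for each $(j,\gamma)$. From now on $|h-z|$ denotes the
distance in $E_N$.

\begin{lemma}\label{random}
Formula \eqref{theta} defines an exact tempered random form. Moreover:
\begin{itemize}
\item[$(i)$] for fixed $z$, the moments of the local $C^k$-norms of $\vartheta$
are bounded independently of $z$, $N$ and $\rho$;
\item[$(ii)$] $|\theta^{0,2}|\le C'\one_{\{|h-z|\le\rho\}}$ and
$|\Lambda\theta|\le C'\one_{\{|h-z|\le r\}}$;
\item[$(iii)$] for fixed $\rho$ we have $\ind D_\theta\to-\sigma(S)/8$ as
$N\to\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $U\subset X$ be open and relatively compact. Lemma \ref{phi} and the
Sobolev inequality in the variable $b$ give
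\[
\sum_\gamma\sup_b\|\Phi(s_{j,b})\|^2_{H^k(\gamma^{-1}U)}
\le C_U\sum_{|l|\le2}\int_\C\|\Phi(\partial_b^ls_{j,b})\|^2_{H^k(X)}\,d^2b<\infty .
\]
So $\vartheta$ is a series with independent signs and square summable terms in
$H^k(U)$. It converges almost surely, and the Khinchin--Kahane inequality gives
$(i)$. A limit of exact forms is exact, and covariance is clear. The sums
defining $A$, $\theta^{0,2}$ and $\Lambda\theta=\Lambda\,dA$ have a bounded
number of non-zero terms near each point, whence $(ii)$. Finally
\[
\E\|\theta\|_{H^k(U)}^2=N^{-2}\sum_{j,\gamma}\int_\C
\|\theta_{j,b}\|^2_{H^k(\gamma^{-1}U)}\,d^2b\le C'N^{-2},
\]
so $(iii)$ follows from Proposition \ref{index}.
\end{proof}

We now put
\[
M=N/\rho,\qquad m=\big(|dh|^2+M^{-1}\big)^{1/2},\qquad
X_\An=\{2\rho<|h-z|<6\rho\}.
\]
Let $\Delta=m\circ\db_F\circ m^{-1}$, acting on $L_\theta$. Define the leafwise
projection $\Pi$ to be $\one_{[0,1/T]}(\Delta^*\Delta)$ on the leaves contained
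in $X_\An$, and zero on the others.

\begin{proposition}\label{few}
If $\rho$ is small enough, then $\tau_F(\Pi)\le C\delta M^{-2}$ for all
$N\geq N_0(a)$.
\end{proposition}
\begin{proof}
A given point $x$ lies in $X_\An$ with probability $32\pi M^{-2}$.
Conditionally on this event, $z=h(x)-\rho t$ with $t$ uniform in $\An$. As
$\one_{[0,1/T]}(\lambda)\le e^{1-T\lambda}$, we obtain
\begin{equation}\label{palm}
\tau_F(\Pi)\le CM^{-2}\int_\mF\E_{\eps,t}
\big[e^{-T\Delta^*\Delta}(x,x)\big]\,d\!\vol(x).
\end{equation}
On the leaf through $x\in X^\circ$ both cut-offs are equal to $1$, so
\[
A^{0,1}=t^{-1}\sum_{j,\gamma}\eps_{j,\gamma}\,
\gamma_*a_j^{\,h(x)-p(\gamma)-\rho t}.
\]
Let $\rho\to0$, with $N\geq N_0(a)$ varying arbitrarily. On this leaf $A^{0,1}$
tends to $t^{-1}\ba$, uniformly with all derivatives. Also $\log m\to\log|dh|$
in $C^\infty_{\rm loc}$, since $M\to\infty$. By Lemma \ref{random} $(i)$ the
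form $\rho\vartheta$, hence its chosen primitive, tends to $0$ in probability.
So $\Delta\to\Delta_a$ in probability in $C^\infty_{\rm loc}$.

By Lemma \ref{heat} $(ii)$ the heat kernel in \eqref{palm} converges in
probability to that of $\Delta_a$. By Lemmas \ref{heat} $(i)$, \ref{geometry}
and \ref{random} $(i)$ its second moment is bounded uniformly in $x$, $\rho$
and $N$. Hence the integral in \eqref{palm} tends to the left-hand side of
\eqref{choice}.
\end{proof}

We fix such a $\rho$. The only parameter left is $N$.

\section{The estimate of the index}\label{estimate}

\begin{theorem}\label{main}
If $q(S)>0$ and \emph{(H1)}, \emph{(H2)} hold, then $\sigma(S)\ge0$.
\end{theorem}

This section is devoted to the proof. By Lemma \ref{random} $(iii)$ it is
enough to show that
\begin{equation}\label{goal}
\ind D_\theta\le C\delta+o(1)\qquad(N\to\infty),
\end{equation}
since $C$ does not depend on $\delta$. We first deform $D_\theta$ so that
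derivatives along the leaves become very expensive, and then bound the kernel
of the deformed operator.

\subsection{A weight}
\begin{lemma}\label{weight}
For $N$ large there is a smooth function $\psi\ge0$ on $E_N$ such that $\psi=0$
for $|t|\le\rho$, $\psi\ge2\log M$ for $|t|\ge2\rho$, and
\[
c_0+\psi_{t\bar t}\le CM^2\,\one_{\{3\rho\le|t|\le5\rho\}}
+C'\log N\;\one_{\{|t|\le5\rho\}} .
\]
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the Green function of $\C/\Z[i]$, so that
$\mathcal G_{w\bar w}=-1$ away from $0$ and
$\mathcal G(w)-\pi^{-1}\log|w|^2$ is smooth and vanishes at $0$. Put
\[
\psi_0(t)=\mathcal G(t/N)-\pi^{-1}\log(4\rho/N)^2 .
\]
On $|t|\le5\rho$ the difference $\psi_0-\pi^{-1}\log|t/4\rho|^2$ tends to $0$
in $C^2$. So for $N$ large $\psi_0\le-\frac1{10}$ on $|t|\le3\rho$ and
$\psi_0\ge\frac1{10}$ on $|t|=5\rho$. By the minimum principle the last
inequality holds on all of $|t|\ge5\rho$. Fix a smooth function $f\ge0$ with
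$f(x)=0$ for $x\le-\frac1{10}$ and $f(x)=x$ for $x\ge\frac1{10}$. Then
\[
\psi=c_0N^2f(\psi_0)+2\log M\cdot\eta_1(t/2\rho)
\]
has the required properties.
\end{proof}

We write $\psi$ also for $\psi(h-z)$, and put $W=e^\psi\ge1$. This function is
constant on the leaves and bounded for each $N$.

\subsection{Deformation of the Dirac operator}
On $X^\circ$, let $G$ be the endomorphism of $\Lambda^{0,1}$ which is $W^{-1/2}$
on the line spanned by $d\bar h$ and $W^{1/2}$ on the orthogonal line. For
$0\le\lambda\le1$ set
\[
D^{(\lambda)}(\alpha,\beta)=G^\lambda\,\db\alpha+G^{-\lambda}\,\db^*\beta .
\]
For compactly supported sections we have
\begin{equation}\label{witten}
\|D^{(\lambda)}(\alpha,\beta)\|^2=\|G^\lambda\db\alpha\|^2
+\|G^{-\lambda}\db^*\beta\|^2+2\re\langle-i\theta^{0,2}\alpha,\beta\rangle .
\end{equation}
Since $G^{\pm1}$ and $\theta^{0,2}$ are bounded, the graph norms of all the
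$D^{(\lambda)}$ are equivalent to
$\|\alpha\|+\|\beta\|+\|\db\alpha\|+\|\db^*\beta\|$, and \eqref{witten} holds
on the common domain of their closures.

The bounded operators $D^{(\lambda)}(1+D_\theta^*D_\theta)^{-1/2}$ depend
continuously on $\lambda$ in norm. By the equivalence of the graph norms and
Proposition \ref{index}, they are left invertible modulo $\tau$-compact
operators, and for $\lambda=0$ invertible. In a $C^*$-algebra the invertible
elements are open and closed among the left invertible ones. So they are all
$\tau$-Fredholm, and (F3) gives
\begin{equation}\label{kernel}
\ind D_\theta\le\dim\ker D^{(1)} .
\end{equation}

Let $(\alpha,\beta)\in\ker D^{(1)}$. Put $\alpha_+=\alpha$, and let $\alpha_-$
be the image of $\beta$ under the antilinear Hodge star. It is a section of
$K_X\otimes L_\theta^{-1}=L_{-\theta}$. The star takes $\db^*\beta$ to
$\pm\db\alpha_-$ and exchanges the two eigenlines of $G$. So
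$|G^{-1}\db^*\beta|=|G\,\db\alpha_-|$, up to the bounded ratio of our two
metrics on $K_S$. Hence \eqref{witten} and Lemma \ref{random} $(ii)$ yield
\begin{equation}\label{basic}
\sum_\pm\|G\,\db\alpha_\pm\|^2\le
C'\sum_\pm\int_{\{|h-z|\le\rho\}}|\alpha_\pm|^2 .
\end{equation}

Let us bound the left-hand side from below. Put $u=W^{-1/2}\alpha_+$ and add
$\frac12(\db\psi-\partial\psi)$ to the connection of $L_\theta$. We get a
unitary connection $\nabla'$, with the same restriction to the leaves, such
that $\db'u=W^{-1/2}\db\alpha_+$. Its curvature is
$\kappa/2+\theta+i\partial\db\psi$. Since $W\ge1$,
\[
4|G\,\db\alpha_+|^2\ge2|\db'u|^2+cW^2|\db_Fu|^2 .
\]
The Bochner--Kodaira identity for sections holds for any unitary connection on
a K\"ahler manifold. Together with \eqref{kappa} it gives
\[
2\|\db'u\|^2\ge\|\nabla'u\|^2+\|u\|^2-
\int_X\big((c_0+\psi_{t\bar t})|dh|^2+\Lambda\theta\big)|u|^2 .
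\]
Let $\zeta$ be a smooth function of $h-z$, with values in $[0,1]$, supported in
$X_\An$ and equal to $1$ for $3\rho\le|h-z|\le5\rho$, with $|d\zeta|\le C'$.
Let $Z=\{|h-z|\le r\}$. Recall that $W=1$ for $|h-z|\le\rho$ and $W\ge M^2$ on
$X_\An$. By Lemmas \ref{random} $(ii)$ and \ref{weight}, for suitable constants
we obtain
\begin{equation}\label{split}
4\|G\,\db\alpha_+\|^2-4C'\int_{\{|h-z|\le\rho\}}|\alpha_+|^2\ \ge\ Q_1(u)+Q_2(u),
\end{equation}
where $C'$ on the left is the constant of \eqref{basic} and
\begin{align*}
Q_1(u)&=\tfrac12\big(\|\nabla'u\|^2+\|u\|^2\big)-C'\log N\,\|\one_Zu\|^2,\\
Q_2(u)&=\tfrac12\big(\|\nabla'u\|^2+\|u\|^2\big)+\|u\,d\zeta\|^2
+cM^4\|\db_F(\zeta u)\|^2-CM^2\|m\zeta u\|^2 .
\end{align*}
The term $\|u\,d\zeta\|^2$ has been added to $Q_2$ at the expense of the
constant in $Q_1$.

These are closed semibounded covariant forms. Let $V_i^+$ be the spectral
subspace of $Q_i$ for $(-\infty,0]$, so that $Q_i\le0$ on $V_i^+$ and
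$Q_i(u)>0$ for $0\neq u\perp V_i^+$. Define $V_i^-$ in the same way for
$L_{-\theta}$. Changing all signs $\eps_{j,\gamma}$ turns $\theta$ into
$-\theta$, so $\dim V_i^-=\dim V_i^+$. If $W^{-1/2}\alpha_\pm$ is orthogonal to
$V_1^\pm$ and $V_2^\pm$ for both signs, then \eqref{basic} and \eqref{split}
force $\alpha_\pm=0$. So (F1) and \eqref{kernel} give
\begin{equation}\label{reduction}
\ind D_\theta\le2\dim V_1^++2\dim V_2^+ .
\end{equation}

\subsection{The contribution of the poles}
\begin{lemma}\label{V1}
We have $\dim V_1^+\le C'N^{-2}(\log N)^2$.
\end{lemma}
\begin{proof}
Let $\zeta_1$ be a smooth function of $h-z$, with values in $[0,1]$ and bounded
gradient, equal to $1$ on $Z$ and supported in $Z_1=\{|h-z|\le2\}$. For
$u\in V_1^+$ and $w=\zeta_1u$ we have
\[
\|u\|^2+\|\nabla'w\|^2\le C'\log N\,\|w\|^2 .
\]
In particular $u\mapsto w$ is injective. Let $R=e^{-s\nabla'^*\nabla'}$, with
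$s^{-1}=4C'\log N$. By \eqref{smoothing} we have
$\|R\one_{Z_1}w\|\ge\frac12\|w\|$. Therefore (F1), (F2) and \eqref{gauss} give
\[
\dim V_1^+\le4\|R\one_{Z_1}\|_2^2\le Cs^{-2}\,\E\vol(\mF\cap Z_1)
\le Cs^{-2}N^{-2}.\qedhere
\]
\end{proof}

\subsection{The contribution of the annuli}
\begin{lemma}\label{V2}
We have $\dim V_2^+\le CM^2\tau_F(\Pi)+o(1)$ as $N\to\infty$.
\end{lemma}
\begin{proof}
For $u\in V_2^+$ put $w=m\zeta u$. The inequality $Q_2(u)\le0$ shows that
$u\mapsto w$ is injective and that
\begin{equation}\label{two}
\|\nabla'(\zeta u)\|\le CM\|w\|,\qquad
\|\Delta w\|=\|m\,\db_F(\zeta u)\|\le CM^{-1}\|w\| .
\end{equation}
As $w$ is supported in $X_\An$, for $N$ large we get
\begin{equation}\label{low}
\|w-\Pi w\|\le T^{1/2}\|\Delta w\|\le\tfrac14\|w\| .
\end{equation}

Next we use the conformal metric $\hat g=M^2m^2g$. We have
$|\nabla^k\log m|\le C_km^{-k}$, $m^{-1}\le Mm$ and $Mm\ge1$. Hence $\hat g$
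has bounded geometry uniformly in $M$, and $m$ varies by a bounded factor on
its unit balls. Identify $L^2(g)$ with $L^2(\hat g)$ by the isometry
$w\mapsto\hat w=(Mm)^{-2}w$, which preserves $\tau$. Then
$\hat w=M^{-2}m^{-1}\zeta u$, and by \eqref{two}
\[
\|\nabla'\hat w\|^2_{\hat g}=\int_XM^2m^2|\nabla'\hat w|^2\,d\!\vol
\le2M^{-2}\big(\|\nabla'(\zeta u)\|^2+\|\zeta u\,d\log m\|^2\big)\le C\|w\|^2 .
\]
Let $R$ be the heat operator of $\nabla'$ for the metric $\hat g$, at a time
$s$ so small that \eqref{smoothing} gives $\|w-Rw\|\le\frac14\|w\|$. This $s$
depends only on the last constant $C$. By \eqref{low} we have
$\|R\Pi w\|\ge\frac12\|w\|$, so (F1) and (F2) give
\begin{equation}\label{HS}
\dim V_2^+\le4\|\Pi R\|_2^2
\le8\|\one_{Y\cap X_\An}R\|_2^2+8\|\Pi\one_{X\setminus Y}R\|_2^2,
\end{equation}
where $Y=\{|dh|^2\le M^{-1}\}$.

On $Y$ the volume form of $\hat g$ is at most $4M^2d\!\vol$, and a given point
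lies in $X_\An$ with probability $32\pi M^{-2}$. So by \eqref{gauss} the first
term on the right of \eqref{HS} is at most $C\vol(Y\cap\mF)$, which tends to
$0$.

For the second term, disintegrate the volume of $\hat g$ as
$d\hat\mu\,d^2h$, with $\hat\mu=M^4m^4\mu$. Let
$\hat\pi(x)=(Mm)^{-4}\Pi(x,x)$ be the diagonal of the kernel of $\Pi$ with
respect to $\hat\mu$. Fix $y\in X$ and put
$f_y=\one_{X\setminus Y}R(\cdot,y)$. Since $\Pi$ is a projection, on each leaf
$F$ we have
\begin{equation}\label{CS}
\|\Pi f_y\|^2_{L^2(F,\hat\mu)}\le\Big(\int_F|f_y|\,\hat\pi^{1/2}d\hat\mu\Big)^2
\le\int_F|f_y|\,d\hat\mu\cdot\int_F|f_y|\,\hat\pi\,d\hat\mu .
\end{equation}
The density of $\hat\mu$ with respect to the $\hat g$-area of $F$ is a constant
multiple of $M^2m^2|dh|^{-2}$, so it is at most $CM^2$ outside $Y$. By Lemma
\ref{geometry} $(iii)$, the $\hat g$-area of $F$ in a unit ball of $\hat g$ is
bounded. Summing the Gaussian bound \eqref{gauss} over a covering by unit balls
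we find $\int_F|f_y|\,d\hat\mu\le CM^2$.

Now integrate \eqref{CS} over all leaves and over $y\in\mF$, and exchange the
roles of $x$ and $y$ as in \eqref{transport}. With all integrals taken for
$\hat g$, we obtain
\[
\|\Pi\one_{X\setminus Y}R\|_2^2
\le CM^2\,\E\int_\mF\hat\pi(x)\int_X|R(x,y)|\,dy\,dx
\le CM^2\,\E\int_\mF\hat\pi(x)\,dx=CM^2\tau_F(\Pi).\qedhere
\]
\end{proof}

Inequality \eqref{goal} follows from \eqref{reduction}, Lemmas \ref{V1} and
\ref{V2} and Proposition \ref{few}. So Theorem \ref{main} is proved.

By the Hurewicz theorem every class in $H_2(X,\Z)$ is represented by a sphere.
Thus (H1) says that $K_X$ has even degree on all spheres, and (H2) says that
square integrable holomorphic $2$-forms have no periods on spheres. Hence
Theorem B is the contrapositive of Theorem \ref{main}.

\section{Aspherical surfaces}\label{applications}

\begin{theorem}\label{aspherical}
Let $S$ be a compact K\"ahler surface with $\pi_2(S)=0$ which has an irregular
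finite \'etale cover. Then $K_S^2\ge8\chi(\mO_S)$.
\end{theorem}
\begin{proof}
Both sides are multiplicative in finite \'etale covers, so we may assume
$q(S)>0$. Since $H_2(X,\Z)=\pi_2(S)=0$, conditions (H1) and (H2) hold and
Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{geography}
An aspherical irregular surface of general type satisfies
$8\chi\le K^2\le9\chi$, and both bounds are attained for every $\chi\ge1$. If
$p_g=q=1$, then $K^2$ is $8$ or $9$, and both cases occur.
\end{corollary}
\begin{proof}
The lower bound is Theorem \ref{aspherical} and the upper bound is the
Bogomolov--Miyaoka--Yau inequality. The surfaces of \cite{Pol08} are covered by
the bidisc and have $p_g=q=1$, $K^2=8$. The Cartwright--Steger surface is
covered by the ball and has $p_g=q=1$, $K^2=9$ (\cite{CKY17}). Being irregular,
they have connected \'etale covers of every degree, and these are again
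aspherical and irregular.
\end{proof}

\begin{corollary}
Let $f\colon S\to B$ be a fibration of a smooth projective surface over a curve
of positive genus, and let $\chi_f=\deg f_*\omega_{S/B}$. If
$K_{S/B}^2<8\chi_f$, then $\pi_2(S)\ne0$.
\end{corollary}
\begin{proof}
The surface $S$ is irregular and $K_{S/B}^2-8\chi_f=K_S^2-8\chi(\mO_S)$.
\end{proof}

\begin{remark}\label{open}
Irregularity enters the proof through the function $h$, which lets us make the
density of the poles tend to $0$ while the cost of each one stays bounded. We
have no substitute for it when all finite \'etale covers of $S$ are regular.
Moreover the argument is a limiting one and gives no information on the case of
equality. It is natural to ask whether an aspherical irregular surface of
general type with $K^2=8\chi$ must be isogenous to a product. If so, the
aspherical surfaces with $p_g=q=1$ and $K^2=8$ would be exactly those
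classified in \cite{Pol08} and \cite{CP09}.
\end{remark}

\end{document}
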